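\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\renewcommand{\labelenumi}{\theenumi}
\renewcommand{\theenumi}{(\roman{enumi})}

\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\F{\mathbf{F}}
\def\C{\mathbf{C}}
\def\Fp{\F_p}
\def\O{\mathcal{O}}
\def\cC{\mathcal{C}}
\def\cD{\mathcal{D}}
\def\cG{\mathcal{G}}
\def\cU{\mathcal{U}}
\def\q{\mathfrak{q}}
\def\Qq{\mathfrak{Q}}
\def\Hom{\mathrm{Hom}}
\def\Gal{\mathrm{Gal}}
\def\Cl{\mathrm{Cl}}
\def\loc{\mathrm{loc}}
\def\coker{\mathrm{coker}}
\def\N{\mathbf{N}}
\def\too{\longrightarrow}

\title[Class field towers of arithmetically equivalent fields]
{Class field towers of \\ arithmetically equivalent number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
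Let $p$ be a prime. We show that any finite list of finite $p$-groups
is the list of $p$-class field tower groups of number fields with
isomorphic adele rings, and hence with the same zeta function.
In particular the $p$-class groups of two such fields can be prescribed
independently, so there is no prime $p$ for which the zeta function
determines the $p$-part of the class number. We also construct, for every
$p$, two number fields with isomorphic adele rings, one with class number
prime to $p$ and the other with an infinite $p$-class field tower.
\end{abstract}

\maketitle

\section{Introduction and main results}

Two number fields are \emph{arithmetically equivalent} if they have the
same zeta function. Such fields have the same product of class number and
regulator. This paper is about how different their class groups and class
field towers can be.

Our fields will satisfy a stronger condition. We call $K$ and $K'$
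\emph{locally isomorphic} if $K\otimes\Q_v\cong K'\otimes\Q_v$ as
$\Q_v$-algebras for every place $v$ of $\Q$. Locally isomorphic fields have
isomorphic adele rings and are arithmetically equivalent.

We begin with two consequences of our constructions. De Smit \cite{dS1}
considered the question whether, for a given prime $p$, the zeta function
of a number field determines the $p$-part of its class number. The first
theorem answers this for every $p$.

\begin{thm}
\label{classgroups}
Suppose $p$ is a prime and $A$, $A'$ are finite abelian $p$-groups. Then
there are locally isomorphic number fields $K$, $K'$ and an abelian group
$B$ of order prime to $p$ such that
$$
\Cl(K)\cong A\times B,\qquad \Cl(K')\cong A'\times B.
$$
In particular every power of $p$ is the quotient of the class numbers of
two arithmetically equivalent fields.
\end{thm}

The second theorem shows that the adele ring does not even determine
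whether the $p$-class field tower is finite.

\begin{thm}
\label{infinite}
For every prime $p$ there are locally isomorphic number fields $K$, $K'$
such that the class number of $K$ is prime to $p$ and the $p$-class field
tower of $K'$ is infinite.
\end{thm}

Fix a prime $p$ for the rest of the paper ($p=2$ is allowed). We write
$h(K)$ for the class number of $K$, and $\cG(K)$ for the Galois group of the
maximal unramified pro-$p$ extension of $K$. The abelianization of $\cG(K)$
is the $p$-part of $\Cl(K)$.

\subsection{Controlling several towers at once}
Subgroups $H$, $H'$ of a finite group $G$ are \emph{Gassmann equivalent} if
$G/H$ and $G/H'$ have the same permutation character. Equivalently, there is
a bijection $H\to H'$ that sends each element to one of its $G$-conjugates.
If $G=\Gal(L/k)$, then the fixed fields $L^H$ and $L^{H'}$ are
arithmetically equivalent.

Perlis \cite{perlis} compared the class groups of such fields, and showed
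in particular that they agree away from the primes dividing $|G|$. De Smit
and Perlis \cite{dSP} found locally isomorphic fields with different
$2$-class numbers, and de Smit \cite{dS1} found arithmetically equivalent
fields with different $3$-class numbers. These examples were obtained by
computation, and we know of published examples only for a few small primes.
For odd $p$, a pair with different $p$-class numbers must have degree at
least $2p+2$ \cite{dS2}. Bartel and Page \cite{BP} solved the analogous
problem for the homology of isospectral $3$-manifolds, for all primes.

For a single field, Ozaki \cite{ozaki} proved that every finite $p$-group is
of the form $\cG(K)$. Theorem \ref{classgroups} follows from the following
simultaneous version of his theorem.

\begin{thm}
\label{towers}
Suppose $P_1,\ldots,P_n$ are finite $p$-groups. Then there are locally
isomorphic number fields $K_1,\ldots,K_n$ with $\cG(K_i)\cong P_i$ for
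$1\le i\le n$.
\end{thm}

We treat one prime at a time, and our fields have large degree. We do not
decide whether the bound $2p+2$ is attained for every odd $p$.

\subsection{Controlling the inertia groups}
Ozaki's theorem already gives arithmetically equivalent fields whose tower
groups are any two Gassmann equivalent subgroups of a $p$-group. But such
subgroups have the same order, so this cannot produce even one pair with
$p\nmid h(K)$ and $p\mid h(K')$. For that we need ramification.

\begin{defn}
A \emph{marked group} is a pair $(G,\cC)$, where $G$ is a finite $p$-group
and $\cC$ is a set of subgroups of order $p$ that is stable under
conjugation. For a subgroup $H\subset G$, let $H^{\cC}$ be the subgroup
generated by the members of $\cC$ contained in $H$, and put
$$
\pi(H):=H/H^{\cC}.
$$
A Galois extension $L/k$ of totally imaginary number fields, with group $G$,
\emph{realizes} $(G,\cC)$ if
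\begin{itemize}
\item $p\nmid h(L)$,
\item the nontrivial inertia groups of $L/k$ are exactly the members of $\cC$,
\item every ramified prime is prime to $p$, and its decomposition group is
equal to its inertia group.
\end{itemize}
\end{defn}

In this situation $\cG(L^H)=\pi(H)$. Theorem \ref{towers} therefore splits
into an arithmetic statement and a group-theoretic one.

\begin{thm}
\label{realize}
Every marked group is realized by extensions $L/k$ with $[k:\Q]$
arbitrarily large.
\end{thm}

\begin{thm}
\label{groups}
Suppose $P_1,\ldots,P_n$ are finite $p$-groups. Then there are a marked
group $(G,\cC)$ and Gassmann equivalent subgroups $H_1,\ldots,H_n$ of $G$
with $\pi(H_i)\cong P_i$ for $1\le i\le n$.
\end{thm}

\subsection{Remarks on the proofs}
When $\cC$ is empty, Theorem \ref{realize} is Ozaki's theorem. Our proof
follows the plan of Ozaki, as simplified by Hajir, Maire and Ramakrishna
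\cite{HMR}. One climbs a central series, removes unwanted ramification by
changing the base field, and uses free submodules of the unit group to keep
the class number prime to $p$. The local conditions are corrected at each
stage as in the method of Scholz and Reichardt.

Every step is a twist by a character ramified at one new prime, whose
Frobenius induces a chosen linear form on a finite group of cohomology
classes. The same device controls the Selmer groups of quadratic twists in
work of Mazur and Rubin \cite[\S\S3, 5]{MR}. We give the argument in full,
since we have to follow the inertia groups through it.

Theorems \ref{infinite} and \ref{groups} rest on an explicit pair of
Gassmann equivalent vector spaces (Lemma \ref{pair}). One is spanned by its
marked lines, and the marked lines of the other span a subspace of
codimension $s$. Inserting the pair with $s=1$ into one coordinate of a
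twisted wreath product replaces $\pi(H)$ by any central extension with
kernel of order $p$. Realizing the pair with $s$ proportional to the degree
of the base field gives an infinite tower.

\subsection{Plan of the paper}
In \S\ref{units} we relate class numbers to the reduction of units, and in
\S\ref{twisting} we construct the auxiliary primes. Theorem \ref{realize} is
proved in \S\ref{realizeproof} and Theorem \ref{groups} in
\S\ref{enlarging}. We deduce Theorems \ref{classgroups} and \ref{towers} in
\S\ref{mainproof}, and prove Theorem \ref{infinite} in \S\ref{infiniteproof}.

\section{Units and class numbers}
\label{units}

The number fields denoted by $k$, $K$, $L$ below are totally imaginary, and
$r(k):=[k:\Q]/2$. If $G$ is a pro-$p$ group, $d(G)$ is its minimal number of
generators. If $A$ is a finite abelian group, $d(A):=\dim_{\Fp}A/pA$.

\begin{defn}
For a number field $L$, let
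$$
E(L):=\O_L^\times\otimes\Fp\subset L^\times/(L^\times)^p.
$$
Suppose $T$ is a finite set of primes of a subfield of $L$, none dividing
$p$. Let
$$
\loc_T:E(L)\too\textstyle\bigoplus_{w}\F_w^\times\otimes\Fp
$$
be the reduction map, where $w$ runs through the primes of $L$ above $T$ and
$\F_w$ is the residue field. Let $R_T(L)$ be the maximal elementary abelian
$p$-extension of $L$ unramified outside $T$.
\end{defn}

\begin{lem}
\label{genus}
Suppose $p\nmid h(L)$.
\begin{enumerate}
\item
The Artin map identifies $\coker(\loc_T)$ with $\Gal(R_T(L)/L)$, and sends
the summand at $w$ onto the inertia group of $w$.
\item
If $\dim\coker(\loc_T)\le1$ and $L'/L$ is cyclic of degree $p$ and
unramified outside $T$, then $p\nmid h(L')$.
\end{enumerate}
\end{lem}

\begin{proof}
Assertion (i) is class field theory. For (ii), suppose $p\mid h(L')$. The
$p$-group $\Gal(L'/L)$ has nonzero coinvariants on $\Cl(L')\otimes\Fp$, so
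there is an unramified extension $L''/L'$ of degree $p$ that is Galois over
$L$. The group $\Gal(L''/L)$ has order $p^2$, so it is abelian. It is
generated by its inertia groups because $p\nmid h(L)$, and these have order
at most $p$. Thus $L''\subset R_T(L)$, which contradicts (i).
\end{proof}

\begin{defn}
Suppose $G$ is a finite $p$-group. A \emph{tame $G$-extension} is a Galois
extension $L/k$ with group $G$ that is unramified above $p$. If it is
ramified at exactly $t$ primes of $k$, we put
$$
\delta(L/k):=1+t+d(\Cl(L)).
$$
\end{defn}

\begin{lem}
\label{free}
For every finite $p$-group $G$ there is a constant $c(G)>0$ such that, for
every tame $G$-extension $L/k$, the $\Fp[G]$-module $E(L)$ has a free direct
summand of rank at least $r(k)-c(G)\delta(L/k)$.
\end{lem}

\begin{proof}
Let $N:=\sum_{g\in G}g$. The ring $\Fp[G]$ is self-injective with socle
$\Fp N$. So if $Ne_1,\ldots,Ne_m$ are linearly independent, then
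$e_1,\ldots,e_m$ are a basis of a free direct summand. It is therefore enough
to bound $\dim NE(L)$ from below. We have $\dim E(k)\ge r(k)-1$, and the
kernel of $E(k)\to E(L)$ embeds in $H^1(G,\mu_p(L))$, which has dimension at
most $d(G)$. Hence
$$
\dim NE(L)\ge r(k)-1-d(G)-d\bigl(\hat H^0(G,\O_L^\times)\bigr).
$$

Let $\cU:=\prod_{w\nmid\infty}\O_w^\times\times\prod_{w\mid\infty}\C^\times$,
and let $C_L$ be the idele class group. The exact sequence
$$
1\too\O_L^\times\too\cU\too C_L\too\Cl(L)\too1
$$
shows that
$$
d\bigl(\hat H^0(G,\O_L^\times)\bigr)\le d\bigl(\hat H^0(G,\cU)\bigr)
+d\bigl(\hat H^{-1}(G,C_L)\bigr)+d\bigl(\hat H^{-2}(G,\Cl(L))\bigr).
$$
Since the ramification is tame, $\hat H^0(G,\cU)$ is a product of at most
$t$ cyclic groups. By Tate's theorem
$\hat H^{-1}(G,C_L)\cong\hat H^{-3}(G,\Z)$ \cite[Chapter VII]{CF}, which
depends only on $G$. Finally $\hat H^{-2}(G,\Cl(L))=H_1(G,\Cl(L))$ is a
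subquotient of $\Cl(L)^{|G|}$. The lemma follows.
\end{proof}

\section{Twisting at one auxiliary prime}
\label{twisting}

\begin{lem}
\label{cheb}
Suppose $W$ is a finite subgroup of $L^\times/(L^\times)^p$ and
$\phi:W\to\Fp$ is a homomorphism. Then there are infinitely many primes
$\Qq$ of $L$ of degree one, with an isomorphism
$\iota:\F_\Qq^\times\otimes\Fp\to\Fp$, such that
$$
\iota(u\bmod\Qq)=\phi(u)\quad\text{for every $u\in W$}.
$$
We may also prescribe the Frobenius of $\Qq$ in any finite abelian extension
of $L$ that is linearly disjoint from $L(\mu_p,W^{1/p})$.
\end{lem}

\begin{proof}
Since $[L(\mu_p):L]$ is prime to $p$, Kummer theory gives
$$
\Gal(L(\mu_p,W^{1/p})/L(\mu_p))=\Hom(W,\mu_p).
$$
Fix a generator $\zeta$ of $\mu_p$ and apply the Chebotarev theorem to the
element $u\mapsto\zeta^{\phi(u)}$. The map $\iota$ is given by the $p$-th
power residue symbol.
\end{proof}

Suppose that $L/k$ is Galois with group $G$, that $E(L)\subset W$, and that
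$\Qq$ is unramified over $k$. Then the prime $\q$ of $k$ below $\Qq$ splits
completely in $L$. Transporting $\iota$ to the primes $g\Qq$ identifies the
target of $\loc_\q$ with the $G$-module $\Fp[G]$, and
\begin{equation}
\label{locformula}
\loc_\q(u)=\sum_{g\in G}\phi(g^{-1}u)\,g\qquad\text{for $u\in E(L)$}.
\end{equation}
Every $G$-homomorphism $E(L)\to\Fp[G]$ has this form, with $\phi$ the
coefficient of the identity element.

\begin{defn}
Suppose $L/k$ is a tame $G$-extension. A prime $\q\nmid p$ of $k$ is
\emph{good} for $L/k$ if it splits completely in $L$ and the cokernel of
$\loc_\q$ on $E(L)$ has dimension at most one.
\end{defn}

\begin{lem}
\label{stable}
Suppose $k'/k$ is cyclic of degree $p$ and is ramified at a prime $\q$ that
is good for $L/k$. Then $Lk'/k'$ is a tame $G$-extension. If
$k\subset K\subset L$, $p\nmid h(K)$, and $Kk'/K$ is unramified outside
$\q$, then $p\nmid h(Kk')$.
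\end{lem}

\begin{proof}
We have $L\cap k'=k$, because $\q$ is unramified in $L$. Since $\q$ splits
completely, the norm from $L$ to $K$ maps the cokernel of $\loc_\q$ for $L$
onto the cokernel for $K$. Now apply Lemma \ref{genus}(ii) to $K$.
\end{proof}

We write $G_k$ for the absolute Galois group of a field $k$, and use class
field theory to view characters of $G_{k_v}$ as characters of $k_v^\times$.

\begin{lem}
\label{character}
Suppose $L/k$ is a tame $G$-extension and $E(L)$ has a free submodule of
rank $d(G)$. Suppose $S$ is a finite set of primes of $k$, and
$\psi_v\in\Hom(G_{k_v},\Fp)$ for $v\in S$ satisfy
\begin{equation}
\label{orth}
\sum_{v\in S}\psi_v(a)=0\quad\text{for every $a\in k^\times\cap(L^\times)^p$}.
\end{equation}
Then there is a $\psi\in\Hom(G_k,\Fp)$ that restricts to $\psi_v$ for every
$v\in S$ and is ramified at exactly one prime outside $S$, and that prime is
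good for $L/k$.
\end{lem}

\begin{proof}
Enlarge $S$, taking $\psi_v=0$ at the new primes, so that $S$ generates
$\Cl(k)$. Let $W_0$ be the image of the $S$-units $\O_{k,S}^\times$ in
$L^\times/(L^\times)^p$. By \eqref{orth}, the formula
$f(a):=-\sum_{v\in S}\psi_v(a)$ defines a linear form on $W_0$.

Let $g_1,\ldots,g_d$ generate $G$, where $d=d(G)$, and let $e_1,\ldots,e_d$
be a basis of a free submodule $W_1\subset E(L)$. With $N=\sum_g g$ we have
$Ne_i\in W_0$. Define a linear form $\phi$ on $W_1$ by
\begin{equation}
\label{phi}
\sum_{g\in G}\phi(g^{-1}e_i)\,g=g_i-1+f(Ne_i)\qquad(1\le i\le d).
\end{equation}
Taking augmentations gives $\phi(Ne_i)=f(Ne_i)$. The space $W_0\cap W_1$ is
fixed by $G$, so it is spanned by the $Ne_i$. Hence $\phi$ and $f$ have a
common extension, again denoted by $\phi$, to $W:=W_0+E(L)$.

Choose $\Qq$ and $\iota$ by Lemma \ref{cheb}, with $\Qq$ unramified over $k$
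and lying above a prime $\q\notin S$. By \eqref{locformula}, the image of
$\loc_\q$ is a left ideal of $\Fp[G]$ containing the elements \eqref{phi}.
Either one of them is a unit, or they generate the augmentation ideal. In
both cases $\q$ is good.

Since $S$ generates $\Cl(k)$, the idele class group of $k$ is
$$
\Bigl(\prod_{v\in S\text{ or }v\mid\infty}k_v^\times
\times\prod_{v\notin S,\ v\nmid\infty}\O_v^\times\Bigr)\Big/\O_{k,S}^\times.
$$
The character $(x_v)\mapsto\sum_{v\in S}\psi_v(x_v)+\iota(x_\q\bmod\Qq)$
vanishes on $\O_{k,S}^\times$, because $\phi=f$ on $W_0$. The corresponding
character of $G_k$ is the desired $\psi$.
\end{proof}

Condition \eqref{orth} can fail when $\mu_p\subset k$. A preliminary base
change removes it.

\begin{prop}
\label{twist}
For every finite $p$-group $G$ there is a constant $C(G)$, with $C(1)=0$,
that has the following property. Suppose $L/k$ is a tame $G$-extension with
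$r(k)\ge C(G)\delta(L/k)$. Suppose $S$ is a finite set of primes of $k$, and
$\psi_v\in\Hom(G_{k_v},\Fp)$ for $v\in S$. Then there are:
\begin{enumerate}
\item
a cyclic extension $k'/k$ of degree $p$, split at every prime of $S$ and
ramified at exactly one prime, which is good for $L/k$,
\item
a character $\psi\in\Hom(G_{k'},\Fp)$ that restricts to $\psi_v$ at every
prime above $v\in S$ and is ramified at exactly one prime not above $S$,
which is good for $Lk'/k'$.
\end{enumerate}
\end{prop}

\begin{proof}
For $G\ne1$ put $C(G):=(|G|+1)c(G)+d(G)$. Then $E(L)$ has a free submodule
of rank $d(G)$, by Lemma \ref{free} if $G\ne1$ and trivially if $G=1$. Lemma
\ref{character}, with all local characters zero, gives $k'$ as in (i).

Let $\q$ be the prime ramified in $k'/k$. The Galois group of the maximal
pro-$p$ extension of $L$ unramified outside $\q$ has at most
$d(\Cl(L))+|G|$ generators. Schreier's bound for a subgroup of index $p$
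gives $d(\Cl(Lk'))\le p(d(\Cl(L))+|G|)$, and therefore
$$
\delta(Lk'/k')\le p(|G|+1)\delta(L/k).
$$
Since $r(k')=pr(k)$, the module $E(Lk')$ also has a free submodule of rank
$d(G)$.

To obtain (ii) from Lemma \ref{character}, it remains to check \eqref{orth}
for $Lk'/k'$. We have $\mu_p(Lk')=\mu_p(L)$, so
$$
(k'^\times\cap((Lk')^\times)^p)/(k'^\times)^p=H^1(G,\mu_p(L))
=(k^\times\cap(L^\times)^p)/(k^\times)^p.
$$
Thus we need only consider $a\in k^\times$. For such $a$ the sum over the
primes above $S$ is $p\sum_{v\in S}\psi_v(a)=0$.
\end{proof}

\section{Proof of Theorem \ref{realize}}
\label{realizeproof}

\begin{lem}
\label{basechange}
Suppose $L/k$ realizes $(G,\cC)$. Suppose $k'/k$ is as in Proposition
\ref{twist}(i), where $S$ contains the primes ramified in $L/k$. Then
$Lk'/k'$ realizes $(G,\cC)$, and
$r(k')/\delta(Lk'/k')\ge r(k)/\delta(L/k)$.
\end{lem}

\begin{proof}
Lemma \ref{stable} gives $p\nmid h(Lk')$. Each prime ramified in $L/k$ is
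replaced by $p$ primes with the same local extension, and no other prime
ramifies in $Lk'/k'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{realize}]
We show by induction on $|G|$ that for every $b>0$ the marked group
$(G,\cC)$ has a realization with $r(k)\ge b\,\delta(L/k)$. If $G=1$, start
with $\Q(\sqrt{-1})$ and apply Proposition \ref{twist}(i) and Lemma
\ref{basechange} repeatedly.

Suppose $G\ne1$. Fix a central subgroup $Z$ of order $p$, and identify it
with $\Fp$. Let $\bar G:=G/Z$, and let $\bar\cC$ be the set of images of the
members of $\cC$ other than $Z$. We may assume $b\ge C(G)$ and
$b\ge C(\bar G)$. Choose a realization $\bar L/k$ of $(\bar G,\bar\cC)$ with
$r(k)\ge b\,\delta(\bar L/k)$, and let $\bar\rho:G_k\to\bar G$ be the
corresponding surjection. After one application of Lemma \ref{basechange},
we may assume that every conjugacy class in $\bar\cC$ is the class of
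inertia groups of at least $p$ primes of $k$.

\medskip\noindent
\emph{Step 1: local lifts.}
For every prime $v$ we choose a lift $\rho_v:G_{k_v}\to G$ of
$\bar\rho|_{G_{k_v}}$. If $v$ is unramified in $\bar L$, take $\rho_v$
unramified. Otherwise $\bar\rho(G_{k_v})\in\bar\cC$. In that case choose
$I_v\in\cC$ mapping isomorphically onto $\bar\rho(G_{k_v})$, and let
$\rho_v$ be the lift with image $I_v$.

A member of $\bar\cC$ is the image of at most $p$ subgroups of order $p$. So
at most $p$ conjugacy classes in $\cC$ lie above each class in $\bar\cC$,
and we can arrange that every member of $\cC$ other than $Z$ is conjugate to
some $I_v$.

\medskip\noindent
\emph{Step 2: a global lift.}
The obstruction to lifting $\bar\rho$ to $G$ lies in $H^2(k,\Fp)$, and is
locally trivial by Step 1. This group injects into the Brauer group of
$k(\mu_p)$, so the obstruction vanishes by the Hasse principle for Brauer
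groups. Let $\rho_0:G_k\to G$ be a lift, and let $S$ be the set of primes
where it ramifies. For $v\in S$ write $\rho_v=\psi_v\cdot\rho_0|_{G_{k_v}}$
with $\psi_v\in\Hom(G_{k_v},Z)$.

Apply Proposition \ref{twist} to $\bar L/k$ and these characters. We obtain
$k'$ and $\psi$, with $\psi$ ramified at a good prime $\q$. Put
$$
\rho:=\psi\cdot\rho_0|_{G_{k'}}.
$$
At the primes above $v\in S$, the restriction of $\rho$ is conjugate to
$\rho_v$. At $\q$ the decomposition and inertia groups both have image $Z$.
Everywhere else $\rho$ is unramified. In particular $\rho$ is surjective.
Let $L/k'$ be the $G$-extension that it cuts out.

The extension $L/\bar Lk'$ is cyclic of degree $p$. It is unramified outside
$\q$, because $I_v\cap Z=1$. We have $p\nmid h(\bar Lk')$ by Lemma
\ref{basechange}, and $\q$ is good for $\bar Lk'/k'$, so Lemma
\ref{genus}(ii) gives $p\nmid h(L)$. Thus $L/k'$ realizes
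$(G,\cC\cup\{Z\})$. If $t$ primes ramify in $\bar L/k$, then
$$
\delta(L/k')=2+pt\le p\,\delta(\bar L/k),
$$
so $r(k')\ge b\,\delta(L/k')$. If $Z\in\cC$ we are done.

\medskip\noindent
\emph{Step 3: removing $Z$.}
Suppose $Z\notin\cC$. Apply Proposition \ref{twist} to $L/k'$ and the set of
its ramified primes. Use the local character $\rho|_{G_{k'_\q}}$ at $\q$,
and the zero character at the others. We obtain an extension $k''/k'$ and a
character of $G_{k''}$. Let $k'''/k''$ be the cyclic extension cut out by
that character.

By Lemma \ref{basechange}, $Lk''/k''$ realizes $(G,\cC\cup\{Z\})$. The
prescribed local characters become trivial over $Lk''$, so $Lk'''/Lk''$ is
unramified away from the new good prime. Lemma \ref{stable} gives
$p\nmid h(Lk''')$. The primes above $\q$ split completely in $Lk'''/k'''$,
while the local extensions at the other ramified primes are unchanged. Hence
$Lk'''/k'''$ realizes $(G,\cC)$. In passing from $k'$ to $k'''$ we multiply
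$r$ by $p^2$ and $\delta$ by at most $p^2$. This completes the induction.
\end{proof}

\section{Enlarging the unramified quotient}
\label{enlarging}

In this section we prove Theorem \ref{groups}. We first describe the basic
Gassmann pair, which will be used again in \S\ref{infiniteproof}.

\begin{defn}
\label{pairdef}
Fix $s\ge1$. Let $F:=\F_{p^2}$, and let $Y$ be the additive group of $F$.
Let $M$ be the $3s$-dimensional space of $\Fp$-affine maps $m:F\to\Fp^s$. We
let $Y$ act on $V:=F\oplus F\oplus M$ by
$$
y\cdot(a,z,m):=(a,\ z+ya,\ m(\,\cdot\,-y)).
$$
Define a subset $\cD$ and four subspaces of $V$ by
\begin{gather*}
\cD:=\{(a,z,m):a\ne0,\ m(z/a)=0\},\\
U:=\{(a,a^p,m)\},\qquad U':=\{(a,0,m)\},\\
U_0:=\{(a,0,m):m(0)=0\},\qquad Z:=\{(0,0,m):\text{$m$ is constant}\}.
\end{gather*}
Then $\cD$ is stable under $Y$, the space $Z$ is fixed pointwise by $Y$, and
$U'=U_0\oplus Z$.
\end{defn}

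\begin{lem}
\label{pair}
\begin{enumerate}
\item
The set $U\cap\cD$ spans $U$, and the set $U'\cap\cD$ spans $U_0$.
\item
There is a bijection $\beta:U\to U'$ such that $\beta(u)$ lies in the
$Y$-orbit of $u$, and $\beta(u+z)=\beta(u)+z$, for all $u\in U$ and $z\in Z$.
\item
The space $U$ generates $V$ as an $\Fp[Y]$-module.
\end{enumerate}
\end{lem}

\begin{proof}
For $a\ne0$, the vector $(a,a^p,m)$ lies in $\cD$ exactly when
$m(a^{p-1})=0$. So the span of $U\cap\cD$ contains every $(a,a^p,0)$, and
every $(0,0,m)$ such that $m$ vanishes at one of the $p+1$ points $a^{p-1}$.
Given two distinct points of $F$, every affine map is the sum of one
vanishing at the first and one vanishing at the second. Hence the span is
$U$. On the other hand $U'\cap\cD$ consists of the vectors in $U_0$ with
$a\ne0$. This proves (i).

For (ii), let $\beta(a,a^p,m):=(-a^{p-1})\cdot(a,a^p,m)$, using the action
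of $Y$. For each fixed $a$ this is a bijection onto the set of vectors
$(a,0,m')$, and it commutes with adding constants to $m$.

For (iii), note that $y\cdot(1,1,0)-(1,1,0)=(0,y,0)$.
\end{proof}

\begin{prop}
\label{step}
Suppose $(G,\cC)$ is a marked group with Gassmann equivalent subgroups
$H_1,\ldots,H_n$. Suppose $\tilde P\to\pi(H_n)$ is a surjection of
$p$-groups with kernel of order $p$. Then there is a marked group
$(\tilde G,\tilde\cC)$ with Gassmann equivalent subgroups
$\tilde H_1,\ldots,\tilde H_{n+1}$ such that
$$
\pi(\tilde H_i)\cong\pi(H_i)\quad(1\le i\le n),\qquad
\pi(\tilde H_{n+1})\cong\tilde P.
$$
\end{prop}

\begin{proof}
Write $H:=H_n$ and $P:=\pi(H)$. Take $s=1$ in Definition \ref{pairdef}, and
let $D:=V\rtimes Y$, written multiplicatively. Identify its central subgroup
$Z$ with the kernel of $\tilde P\to P$, which is central in $\tilde P$. Let
$D^*$ be the central product of $D$ and $\tilde P$ along $Z$. There is a
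surjection $D^*\to P$ with kernel $D$. The subgroups $U\tilde P$ and
$U'\tilde P$ also map onto $P$, with kernels $U$ and $U'$, and
\begin{equation}
\label{split}
U'\tilde P=U_0\times\tilde P.
\end{equation}

Let $X:=G/H$, with base point $x_0$. Choose coset representatives
$\sigma(x)$ with $\sigma(x_0)=1$, and let $\kappa(g,x)\in P$ be the image of
$\sigma(gx)^{-1}g\sigma(x)\in H$. Then
$\kappa(gg',x)=\kappa(g,g'x)\kappa(g',x)$. Define
$$
\tilde G:=\{(g,f):\text{$g\in G$, $f:X\to D^*$, and $f(x)$ lifts
$\kappa(g,x)$ for every $x$}\},
$$
with multiplication
$$
(g,f)(g',f'):=\bigl(gg',\ x\mapsto f(g'x)f'(x)\bigr).
$$
This is an extension of $G$ by $D^X$, so it is a $p$-group. The pairs with
$f(X)\subset U\tilde P$ form a subgroup $\tilde G_U$, which is an extension
of $G$ by $U^X$.

Let $\tilde\cC$ consist of the subgroups generated by single elements of the
following two kinds:
\begin{itemize}
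\item[(a)]
elements of $D^X$ with one coordinate in $\cD$ and all others trivial,
\item[(b)]
elements $(\tau,f)$ of order $p$ such that $\langle\tau\rangle\in\cC$ and
$f(x)=1$ whenever $\tau x=x$.
\end{itemize}
Both kinds are stable under conjugation. For (a) this holds because $\cD$ is
stable under conjugation in $D^*$. For (b) it holds because conjugation
permutes the coordinates at fixed points and conjugates each of them.

Every $\tau$ with $\langle\tau\rangle\in\cC$ has a lift of kind (b) in
$\tilde G_U$. Indeed, if $\tau x=x$ then
$\sigma(x)^{-1}\tau\sigma(x)\in H^\cC$, so $\kappa(\tau,x)=1$ and we may take
$f(x)=1$. Around a $p$-cycle of $\tau$ the ordered product of the
$\kappa(\tau,x)$ is $1$, so they have lifts in $U\tilde P$ whose ordered
product is $1$.

For $i\le n$, let $\tilde H_i$ be the inverse image of $H_i$ in
$\tilde G_U$. These subgroups are Gassmann equivalent in $\tilde G_U$, and
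hence in $\tilde G$. The group $\tilde H_i^{\tilde\cC}$ contains $U^X$ by
Lemma \ref{pair}(i). Its image in $G$ is exactly $H_i^\cC$, by the
definition of $\tilde\cC$ and the previous paragraph. Therefore
$\pi(\tilde H_i)\cong\pi(H_i)$.

Now put
$$
\tilde H_{n+1}:=\{(h,f)\in\tilde G:\text{$h\in H$, $f(x_0)\in U'\tilde P$,
$f(x)\in U\tilde P$ for $x\ne x_0$}\}.
$$
This is a subgroup because $H$ fixes $x_0$. By Lemma \ref{pair}(ii), the
rule $u\xi\mapsto\beta(u)\xi$, for $u\in U$ and $\xi\in\tilde P$, is a
well-defined bijection $U\tilde P\to U'\tilde P$. It sends each element to a
$D$-conjugate. Applying it to the coordinate $f(x_0)$ gives a bijection
$\tilde H_n\to\tilde H_{n+1}$. This bijection sends each element to its
conjugate by some element of $D^X$ supported at $x_0$. Thus $\tilde H_n$ and
$\tilde H_{n+1}$ are Gassmann equivalent.

Projecting $f(x_0)$ to the second factor of \eqref{split} gives a surjective
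homomorphism $\tilde H_{n+1}\to\tilde P$. It kills the elements of kind (a)
in $\tilde H_{n+1}$, since $U'\cap\cD\subset U_0$. It kills those of kind
(b), since $H$ fixes $x_0$. So $\pi(\tilde H_{n+1})$ maps onto $\tilde P$.

Conversely, Lemma \ref{pair}(i) shows that $\tilde H_{n+1}^{\tilde\cC}$
contains $U_0\times U^{X-\{x_0\}}$, which has index $p$ in the kernel of
$\tilde H_{n+1}\to H$. It also maps onto $H^\cC$, because for $\tau\in H$
the lifts of kind (b) in $\tilde G_U$ lie in $\tilde H_{n+1}$. Hence
$|\pi(\tilde H_{n+1})|\le p|P|=|\tilde P|$, and so
$\pi(\tilde H_{n+1})\cong\tilde P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{groups}]
Start with the trivial marked group, and the list consisting of its only
subgroup. Each $P_i$ is reached from the trivial group by a sequence of
extensions with kernel of order $p$. Proposition \ref{step} can be applied
to any member of the list, and it preserves the groups $\pi(H)$ already
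obtained. After finitely many applications all the $P_i$ occur.
\end{proof}

\section{Proof of Theorems \ref{classgroups} and \ref{towers}}
\label{mainproof}

The next lemma is well known. Part (ii) is due to Perlis \cite{perlis}.

\begin{lem}
\label{gassmann}
Suppose $G=\Gal(L/k)$ is a $p$-group, and $H$, $H'$ are Gassmann equivalent
subgroups of $G$.
\begin{enumerate}
\item
If all decomposition groups of $L/k$ are cyclic, then $L^H$ and $L^{H'}$ are
locally isomorphic.
\item
For every prime $\ell\ne p$ we have
$\Cl(L^H)\otimes\Z_\ell\cong\Cl(L^{H'})\otimes\Z_\ell$.
\end{enumerate}
\end{lem}

\begin{proof}
The $k_v$-algebra $L^H\otimes_k k_v$ is determined by the action of a
decomposition group at $v$ on $G/H$. A finite set with an action of a cyclic
group is determined by its permutation character. This proves (i).

Since $\ell\nmid|G|$, we have
$\Cl(L^H)\otimes\Z_\ell\cong\Hom_G(\Z_\ell[G/H],\Cl(L)\otimes\Z_\ell)$, and
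a $\Z_\ell[G]$-lattice is determined by its character. This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{towers}]
Take $(G,\cC)$ and $H_1,\ldots,H_n$ from Theorem \ref{groups}, and a
realization $L/k$ from Theorem \ref{realize}. All decomposition groups of
$L/k$ are cyclic, so the fields $K_i:=L^{H_i}$ are locally isomorphic.

Since $p\nmid h(L)$, the field $L$ has no nontrivial unramified pro-$p$
extension. Hence the maximal unramified pro-$p$ extension of $K_i$ lies in
$L$. The nontrivial inertia groups of the $p$-extension $L/K_i$ are the
members of $\cC$ contained in $H_i$. Therefore
$\cG(K_i)=\pi(H_i)\cong P_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{classgroups}]
Apply the preceding construction with $P_1=A$ and $P_2=A'$. The $p$-parts of
the two class groups are $A$ and $A'$, and the prime-to-$p$ parts are
isomorphic by Lemma \ref{gassmann}(ii).
\end{proof}

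\section{Proof of Theorem \ref{infinite}}
\label{infiniteproof}

A field that contains $K'$ has an infinite $p$-class field tower, so this
time we cannot control the class number of a common Galois closure. Instead
we realize the module $V$ of Definition \ref{pairdef} directly as a ray
class group modulo $p$.

\begin{prop}
\label{largerank}
Suppose $k_1/k$ is an unramified Galois extension with group $Y$, and
$p\nmid h(k_1)$. Suppose $E(k_1)$ has a free $\Fp[Y]$-summand of rank
$p^2(3s+3)$. Then there are a group $G$ of order $p^6$, a tame $G$-extension
$L/k$ containing $k_1$, and Gassmann equivalent subgroups $H$, $H'$ of $G$
such that:
\begin{enumerate}
\item
$L/k_1$ is elementary abelian, and $L/k$ is unramified outside a set $T$ of
$3s+3$ primes that do not divide $p$ and split completely in $k_1$,
\item
$p\nmid h(L^H)$,
\item
$d(\Cl(L^{H'}))\ge s$.
\end{enumerate}
\end{prop}

\begin{proof}
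We use the notation of Definition \ref{pairdef}. Put $t:=\dim U=3s+2$. By
Lemma \ref{pair}(i) there is a basis $u_1,\ldots,u_t$ of $U$ contained in
$\cD$. Let $u_0:=(0,1,0)$, a vector fixed by $Y$. By Lemma \ref{pair}(iii),
the vectors $u_0,\ldots,u_t$ define a surjection $\Fp[Y]^{t+1}\to V$. Its
kernel has dimension at most $p^2(t+1)$. Using the free summand of $E(k_1)$,
we can therefore choose an exact sequence of $Y$-modules
\begin{equation}
\label{presentation}
E(k_1)\xrightarrow{(\Phi_0,\ldots,\Phi_t)}\Fp[Y]^{t+1}\too V\too0.
\end{equation}

By Lemma \ref{cheb} and \eqref{locformula} there are distinct primes
$\q_1,\ldots,\q_t$ of $k$, prime to $p$ and split completely in $k_1$, with
$\loc_{\q_j}=\Phi_j$. Let $R_0:=R_{\{\q_1,\ldots,\q_t\}}(k_1)$. Lemma
\ref{genus}(i) and \eqref{presentation} give $\Gal(R_0/k_1)=V/\Fp u_0$.

The extension $R_0/k_1$ is unramified above $p$, while
$k_1(\mu_p,E(k_1)^{1/p})/k_1$ is unramified outside $p$. Since
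$p\nmid h(k_1)$, they are linearly disjoint. Fix $\omega\in F-\Fp$. Lemma
\ref{cheb} gives one more prime $\q_0$, split completely in $k_1$, with
$\loc_{\q_0}=\Phi_0$ and with a prime $\Qq_0$ of $k_1$ above it whose
Frobenius in $R_0/k_1$ is the class of $(0,\omega,0)$.

Put $T:=\{\q_0,\ldots,\q_t\}$ and $R:=R_T(k_1)$. Then $R/k$ is Galois, and
$\Gal(R/k_1)=V$ as a $Y$-module. The inertia groups above $\q_j$ are the
$Y$-conjugates of $\Fp u_j$. By Lemma \ref{pair}(ii), $U$ and $U'$ are
Gassmann equivalent in $\Gal(R/k)$. Both contain the normal subgroup $M$. We
take
$$
L:=R^M,\qquad G:=\Gal(L/k),\qquad H:=U/M,\qquad H':=U'/M.
$$
Then (i) holds.

Since $u_0\notin U'$ and $U'\cap\cD\subset U_0$, every inertia group
contained in $U'$ lies in $U_0$. So $R^{U_0}/R^{U'}$ is unramified, with
Galois group $U'/U_0\cong\Fp^s$. This proves (iii).

For (ii), let $K:=R^U$. The map $(a,z,m)\mapsto z-a^p$ identifies
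$\Gal(K/k_1)$ with $F$. The decomposition group of $\Qq_0$ in this group
contains $1$ and $\omega$, so it is all of $\Gal(K/k_1)$.

Suppose $p\mid h(K)$. As in the proof of Lemma \ref{genus}, there is an
unramified extension $\tilde K/K$ of degree $p$ that is Galois over $k_1$.
The subgroup $\Gal(\tilde K/K)$ is central in $\Gal(\tilde K/k_1)$. A
decomposition group at $\Qq_0$ in $\Gal(\tilde K/k_1)$ is a $p$-group with a
normal subgroup of order $p$ and cyclic quotient, so it is abelian. Together
with $\Gal(\tilde K/K)$ it generates $\Gal(\tilde K/k_1)$, which is
therefore abelian.

Since $p\nmid h(k_1)$, this abelian group is generated by its inertia
groups, and these have order at most $p$. Thus $\tilde K\subset R$. As
$\tilde K/K$ is unramified, $\Gal(R/\tilde K)$ contains the inertia elements
$u_1,\ldots,u_t$. These span $U$, so $\tilde K=K$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{infinite}]
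By Theorem \ref{realize} for $(Y,\varnothing)$, there are unramified
$Y$-extensions $k_1/k$ with $p\nmid h(k_1)$ and $r:=r(k)$ arbitrarily large.
Put $s:=\lfloor\epsilon r\rfloor$, where $\epsilon>0$ is a small constant
depending only on $p$. By Lemma \ref{free}, $E(k_1)$ has a free summand of
rank at least $r-c(Y)$. So Proposition \ref{largerank} applies when
$\epsilon$ is small and $r$ is large. Let $L$, $G$, $H$, $H'$ and $T$ be as
in that proposition.

The theorem of Golod and Shafarevich (see \cite[Chapter IX]{CF}) shows that
a totally imaginary field $K'$ has an infinite $p$-class field tower if
$$
d(\Cl(K'))\ge2+2\sqrt{r(K')+1}.
$$
We have $r(L^{H'})=p^4r$ and $d(\Cl(L^{H'}))\ge\lfloor\epsilon r\rfloor$.
Hence $L^{H'}$ has an infinite $p$-class field tower for large $r$.

It remains to make the decomposition groups cyclic. The Galois group of the
maximal pro-$p$ extension of $k_1$ unramified outside $T$ has at most
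$p^2|T|$ generators, by Lemma \ref{genus}(i). Since $[L:k_1]=p^4$,
Schreier's bound gives $d(\Cl(L))\le p^6|T|$, and so
$$
\delta(L/k)\le1+(p^6+1)(3s+3).
$$
There are only finitely many groups of order $p^6$. Thus
$r\ge C(G)\delta(L/k)$ if $\epsilon$ is small enough and $r$ is large.

Apply Proposition \ref{twist} with $S=T$, taking each $\psi_v$ to be nonzero
and unramified. Let $k''/k'$ be the cyclic extension cut out by the
resulting character $\psi$, and put
$$
K:=L^Hk'',\qquad K':=L^{H'}k''.
$$
Each of $k'/k$ and $k''/k'$ is ramified only at a good prime. Two
applications of Lemma \ref{stable} show that $\Gal(Lk''/k'')=G$ and
$p\nmid h(K)$. The field $K'$ contains $L^{H'}$, so its $p$-class field
tower is infinite.

For $v\in T$, the decomposition group in $L/k$ is elementary abelian, so the
residue degree divides $p$. The completions of $k''$ above $v$ are
unramified of degree $p$ over $k_v$. Therefore the decomposition groups of
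$Lk''/k''$ above $v$ are equal to the inertia groups, which are cyclic. All
other primes are unramified in $Lk''/k''$. By Lemma \ref{gassmann}(i), $K$
and $K'$ are locally isomorphic.
\end{proof}

\end{document}
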